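# The magnetic exponent of the Hintermann-Merlini and eight-vertex models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spins on sublattice A of the Hintermann-Merlini model form an eight-vertex model. Their magnetic exponent $y_{h1}=15/8$ has been inferred from the scaling hypothesis and tested numerically at six points of the critical line. We prove it on the whole line. The critical spin correlation is bounded above and below by constant multiples of $|x|^{-1/4}$, which also excludes logarithmic factors. The susceptibility diverges with exponent $\gamma=7/(4y_t)$ on both sides of the transition. The results hold for the isotropic eight-vertex model with any positive four-spin coupling.

## I. Introduction

The exponents of the two-dimensional Ising model [1] do not depend on its couplings. Those of the eight-vertex model do [2,3]. Nevertheless, its critical spin correlation is expected to keep the Ising exponent $\eta=1/4$, a prediction known as weak universality [4].

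The Hintermann-Merlini (HM) model [5] realizes the eight-vertex model with three-spin interactions on the Union-Jack lattice. Each square cell has corner spins $\sigma_1,\dots,\sigma_4$ (sublattice A) and a central spin $s$ (sublattice B), and

$$-\frac{H}{k_BT}=\sum_{\Box}s\,[K(\sigma_1\sigma_2+\sigma_3\sigma_4)+K'(\sigma_2\sigma_3+\sigma_4\sigma_1)],\qquad K,K'>0. \tag{1}$$

Wu [6] obtained its magnetization on sublattice A from the Barber-Baxter formula [7]. With the correlation length [8] and the scaling hypothesis, this suggests $y_{h1}=2-\eta/2=15/8$. Ding, Wang, Zhang and Guo [9] tested this value by transfer matrices and Monte Carlo simulations for six ratios $r=K'/K$. They saw no logarithmic corrections, even at the four-state Potts point $r^*\approx3.348$.

The exact solution does not give the critical spin correlation itself. Rigorous renormalization has controlled energy-type exponents at weak four-spin coupling [10]. Recent work on the six-vertex height function [11] has given the exponents of the four-state Potts model [12] and the Ashkin-Teller polarization at one point [13]. Power-law bounds on the XXZ transverse correlation are known for anisotropy $\Delta\le1/2$ [14]. The preprints [15] treat the six-vertex height function and the Ashkin-Teller currents, and conjectures for the Ashkin-Teller spin are formulated in [16]. The critical HM model has $1/2\le\Delta<1$. As far as we know, its spin exponent has not been proved at any point.

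In this paper we prove it at every point, without the scaling hypothesis. Section II states the results. Sections III and IV establish the off-critical spectrum and magnetization. These agree with known exact results [2,7,8], but we need uniform bounds and prove them directly. Sections V and VI give the upper and lower bounds on the correlation function, and Sec. VII concludes.

## II. Exact solutions and main results

Summing over the B spins leaves spins on $\mathbb Z^2$ with eight-vertex weights $a=\cosh(2K+2K')$, $b=\cosh(2K-2K')$, $c=d=1$. The weight of a cell is proportional to

$$\exp[J(\sigma_1\sigma_3+\sigma_2\sigma_4)+J_4\sigma_1\sigma_2\sigma_3\sigma_4],\qquad e^{4J}=a/b,\quad e^{4J_4}=ab/c^2 .$$

We treat all such models, normalized by

$$a=1+w+\tau,\quad b=1-w-\tau,\quad c=d=w-\tau,\quad w=\cos(\mu/2). \tag{2}$$

The critical line is $\tau=0$. On it, $J_4>0$ means $\pi/2<\mu<\pi$. For the HM model,

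$$w+\tau=\tanh2K\tanh2K',\qquad w-\tau=\frac1{\cosh2K\cosh2K'},$$

and the critical line is the range $2\pi/3\le\mu<\pi$.

Let $G_\tau(x)=\langle\sigma_0\sigma_x\rangle$ in the infinite-volume plus state. Let $M$ be the spontaneous magnetization, so that $M^2=\lim_{|x|\to\infty}G_\tau(x)$. Put

$$\xi=|\tau|^{-\pi/2\mu},\qquad \chi=\sum_x[G_\tau(x)-M^2].$$

Call $x$ *even* if $x_1+x_2$ is even, and abbreviate $G_\tau(n,0)$ to $G_\tau(n)$. The letters $C,\delta$ denote positive constants, and $\asymp$ means equality up to bounded factors.

**Theorem.** Let $\mu$ lie in a compact subset of $(\pi/2,\pi)$ and let $|\tau|$ be small. Then, uniformly:

1. $G_\tau(x)\asymp|x|^{-1/4}$ for even $x$ with $0<|x|\le\xi$. At $\tau=0$ this covers all even $x\ne0$.
2. $0\le G_\tau(x)-M^2\le C|x|^{-1/4}e^{-\delta|x|/\xi}$ for all $x\neq0$.
3. $\chi\asymp\xi^{7/4}$ for both signs of $\tau$.

Summing these bounds at $\tau=0$ shows that the root-mean-square magnetization per site of an $n\times n$ block is $\asymp n^{-1/8}$. This is the statement $y_{h1}=15/8$.

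We use three standard facts about ferromagnets.

**(G)** For small $|\tau|$, both $J$ and $J_4$ are positive and increase with $\tau$ at fixed $w$. By the Griffiths inequalities [17], correlations are nonnegative, supermultiplicative and increasing in $\tau$. This also holds when $\tau$ changes in a single cell.

**(L)** Where the free energy is differentiable in $J$, all translation-invariant Gibbs states agree on products of diagonal bonds [18]. For even $x$ we may then compute $G_\tau(x)$ on a torus.

**(R)** Let $n$ be the largest even integer not exceeding $\max|x_i|$. Reflection positivity gives $0\le G_\tau(x)-M^2\le G_\tau(n)-M^2$. Also $G_\tau(x_1+2,x_2)\le G_\tau(x_1,x_2)$ for $x_1\ge0$ [19]. The duplicated-variable proof of the last inequality only needs that no cell straddles the reflection line.

The arrows of the vertex model are the bond variables $\sigma\sigma'$. Let $X,Y,Z$ be the Pauli matrices, with $\sigma\sigma'$ the eigenvalue of $Z$. The vertex matrix of (2) is

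$$1+(w-\tau)\,X\otimes X+(w+\tau)\,Z\otimes Z, \tag{3}$$

and $\sigma_0\sigma_x$ is a string of $Z$'s along a path from $0$ to $x$. Exchanging $X$ and $Z$ reverses $\tau$. Hence the free energy is even in $\tau$, and $G_{-\tau}$ is the expectation of a string of $X$'s at $\tau$.

## III. Transfer matrix calculations

Let $\tau>0$. Write $\operatorname{snh}u=-i\operatorname{sn}(iu,k)$, with complete elliptic integrals $I,I'$. Let $\tilde R(u)$ have weights

$$a=\operatorname{snh}\lambda,\quad b=k\operatorname{snh}\lambda\operatorname{snh}u\operatorname{snh}(\lambda-u),\quad c=\operatorname{snh}(\lambda-u),\quad d=\operatorname{snh}u .$$

This is Baxter's parametrization [3] with $a\leftrightarrow c$ and $b\leftrightarrow d$, and it satisfies the Yang-Baxter equation. The model (2) is the point $u=\lambda/2$. The duplication formula gives, in terms of the weights (2),

$$\frac{(1-k)^2}{k}=\frac{16w\tau}{abc^2},\qquad k\operatorname{snh}^2\frac\lambda2=\frac ba .$$

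As $\tau\to0$, therefore, $e^{-\pi I/I'}\asymp1-k\asymp\sqrt\tau$ and $\lambda/I'=\mu/\pi+O(\sqrt\tau)$. So

$$e^{\pi I/\lambda}\asymp\xi. \tag{4}$$

The condition $J_4\ge0$ reads $\lambda\ge\lambda':=I'-\lambda$. Apart from the estimates involving $\xi$ and Lemma 2(c), Secs. III and IV apply whenever $0<k<1$ and $I'/2\le\lambda<I'$.

We have $\tilde R(u)\tilde R(-u)=\varrho(u):=\operatorname{snh}^2\lambda-\operatorname{snh}^2u$. On *the strip* $0\le\operatorname{Re}u\le\lambda$, let $\log|\kappa|$ be the harmonic function equal to $\frac12\log\varrho(i\operatorname{Im}u)$ on both edges. This defines a zero-free analytic function $\kappa$ of period $2iI$, positive on the real axis. It continues past the edges, with $\kappa(\lambda-u)=\kappa(u)$ and $\kappa(u)\kappa(-u)=\varrho(u)$.

Put $R=\tilde R/\kappa$ and $\check R=\mathcal PR$, where $\mathcal P$ is the permutation. Then

$$\check R(0)=1,\quad R(u)R(-u)=1,\quad R(\lambda-u)=R(u)^{t_1},\quad R(u)^*=R(\bar u). \tag{5}$$

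For real $\theta_j$ and $g\in\{1,Z,X\}$, define

$$\mathcal L_0(u)=R_{01}(u-i\theta_1)\cdots R_{0L}(u-i\theta_L),\qquad T_g(u)=\operatorname{tr}_0[g_0\mathcal L_0(u)].$$

For each $g$ the $T_g(u)$ commute. Also $T_g(u)^*=T_g(\lambda-\bar u)$ and $T_g(u+2iI)=\pm T_g(u)$.

For imaginary $u$, $\mathcal L$ is unitary, and its four entries obey $\mathcal L_{\alpha\beta}(u)^*=\mathcal L_{\alpha\beta}(\lambda-\bar u)$. By the maximum principle, they have norm at most 1 throughout the strip.

We write $\simeq$ for equality up to $O(e^{-\delta L})$, with constants that may depend locally uniformly on $k,\lambda$. The next two lemmas use fusion [20] and the classification of eigenvalues by their zeros [21].

**Lemma 1.** $T_g(u)T_g(u+\lambda)\simeq1$ in operator norm for $|\operatorname{Re}u|\le\lambda'/4$.

*Proof.* Let $W(u)=R_{0j}(u)R_{0'j}(u+\lambda)$, and let $\Phi=|{++}\rangle+|{--}\rangle$ in the spaces $0,0'$. By (5), $W$ acts as the identity on $\Phi\otimes\mathbb C^2$. Let $\bar W$ be the operator induced on the quotient by $\Phi$. Since $g\otimes g$ fixes $\Phi$,

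$$T_g(u)T_g(u+\lambda)-1=\operatorname{tr}\Big[(g\otimes g)\prod_j\bar W_j(u-i\theta_j)\Big], \tag{6}$$

where the trace is over three dimensions. The range of $W(0)$ lies in $\Phi\otimes\mathbb C^2$, so $\bar W(0)=0$.

Now take $\operatorname{Re}u=\lambda'/2$, so that $u-\lambda'=-\bar u$. From $\operatorname{snh}(u+I')=-1/(k\operatorname{snh}u)$ we get

$$\tilde R_{0'j}(u+\lambda)=\frac{\operatorname{snh}u}{\operatorname{snh}(-\bar u)}\,Y_{0'}\tilde R_{0'j}(-\bar u)Y_{0'} .$$

The prefactor has modulus one. Thus $Y_{0'}WY_{0'}$ equals, up to a phase,

$$W'=\tilde R_{0j}(u)\tilde R_{0'j}(-\bar u)/\varrho(u).$$

Let $F=\mathcal P\tilde R_{00'}(\lambda')$. The Yang-Baxter and inversion relations give $W'^*FW'=F$. The eigenvalues of $F$ are

$$\operatorname{snh}\lambda\pm\operatorname{snh}\lambda',\qquad 2\operatorname{snh}(\lambda-\lambda'),\qquad 0,$$

and $Y_{0'}\Phi$ is the null vector. For $\lambda>\lambda'$, therefore, $\bar W$ and $g\otimes g$ are unitary for an inner product on the quotient.

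So (6) has norm at most 3 on $\operatorname{Re}u=\lambda'/2$. Taking adjoints gives the same bound on $\operatorname{Re}u=-\lambda'/2$, and the case $\lambda=\lambda'$ follows by continuity. The function (6) has period $2iI$ and $L$ zeros on the imaginary axis. The Schwarz lemma on this annulus finishes the proof. The exponential rate only improves as $\lambda'/I$ grows. ∎

Call an eigenvector a *vacuum* if its eigenvalue $t(u)$ has no zero in the strip. Let $\Pi_g$ project on the vacua of $T_g$. We drop the subscript when $g=1$, and write $T_g=T_g(\lambda/2)$.

**Lemma 2.** Let $L$ be large.

(a) $T_1$ and $T_Z$ have two vacua each, and $T_X$ has none. Vacuum eigenvalues are $\simeq\pm1$ on the strip widened by $\lambda'/4$. For $g=1$, $\theta_j=0$ and even $L$, they are $\simeq1$, and the two vacua have $Z^{\otimes L}=1$ and $X^{\otimes L}=\pm1$.

(b) The other eigenvalues are bounded away from modulus 1 on compact subsets of the open strip, and $|t(\lambda/2)|\le e^{-\delta/\xi}$. For $\operatorname{Re}u=\lambda/2$ and even $n\ge L/8$, $T_g(u)^n\simeq\Pi_g$ in trace norm.

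(c) For $\theta_j=0$ and a non-vacuum eigenvalue, we can write $t(\lambda/2)=\pm e^{-E}$ and $t(0)=\pm e^{ip}$, with the same sign and $|p|\le CE$. For the vacua, $E\simeq0$ and $p=0$.

The constants in $e^{-\delta/\xi}$ and $|p|\le CE$ are uniform as $\tau\to0$.

*Proof.* By Lemma 1, $|t|\simeq1$ on both edges, and $t$ has no zero within $\lambda'/4$ of them. Let $\mathcal G$ be the Green function of the strip modulo $2iI$. If $t$ has zeros $u_1,\dots,u_{\mathcal N}$, then

$$\log|t(u)|\simeq-\sum_l\mathcal G(u,u_l). \tag{7}$$

This also holds for first derivatives, because the boundary data are analytic in a fixed neighborhood. As $t(\lambda/2)$ is real, $\mathcal N=0$ implies $t\simeq\pm1$. Lemma 1 extends this to the wider strip.

The numbers $\mathcal N$ are the eigenvalues of

$$\frac i\pi\int_0^{2iI}T_g(u)^{-1}T_g'(u)\,du .$$

This operator is continuous in the parameters and has integer spectrum, so its multiplicities are constant. Deform the $\theta_j$ to zero, and then let $k\to0$ at fixed $\lambda/I'$. Lemma 1 holds uniformly along this path.

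In the limit, $b/a\to0$, $d/a\to0$ and $c/a\to e^{-u}$. So $T_g(u)$ becomes a twisted shift times $e^{-uD}$, where $D$ counts unequal neighboring arrows. For $g=X$ the comparison at the seam is reversed. Hence $\mathcal N$ has multiplicity $2\binom L{\mathcal N}$, with $\mathcal N$ even for $g=1,Z$ and odd for $g=X$. The limiting vacua of $T_1$ are the two uniform rows, and their discrete quantum numbers persist. This proves (a).

The function $\mathcal G$ exceeds the Green function of the infinite strip, so

$$\mathcal G(\lambda/2,u_l)\ge\frac{\sin(\pi\operatorname{Re}u_l/\lambda)}{\cosh(\pi I/\lambda)}\ge\frac\delta\xi .$$

Equation (7) and the multiplicities now give (b).

For (c) we may assume that $E$ is small. Then no zero has $|\operatorname{Im}u_l|\le1$. In the rectangle $[0,\lambda]\times[-1,1]$, the function $\sum_l\mathcal G(u,u_l)$ is positive and harmonic, and vanishes on the vertical sides. Harnack's inequality and reflection bound its gradient on $[0,\lambda]$ by $CE$. Integrating $t'/t$ from $0$ to $\lambda/2$ gives (c). ∎

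The partition function per site is thus Baxter's $\kappa(\lambda/2)$. Let $f(\tau)$ be its logarithm in the normalization (2). Baxter's analysis of this explicit function (Ref. [3], Sec. 10.12) shows that $f$ is an analytic function across $\tau=0$ plus $O(|\tau|^{\pi/\mu})$. Since $f$ is even and $1<\pi/\mu<2$,

$$f(\tau)-f(0)\le C\xi^{-2}. \tag{8}$$

In particular, (L) applies for all small $\tau$.

From now on $\theta_j=0$ and $4\mid L$, unless stated otherwise. We write $S=T(0)$ for the shift. By Lemma 2, the $L\times L$ arrow torus differs from the periodic spin torus by $O(e^{-\delta L})$. Let $G_L$ be its correlation between $0$ and $z=(0,-L/2)$. For even $n,y$ with $n\ge0$,

$$\begin{aligned}G_\tau(n)&=\lim_L\tfrac12\operatorname{tr}(\Pi T_Z^n),\qquad G_{-\tau}(n,y)=\lim_L\tfrac12\operatorname{tr}[\Pi T_X^nT_X(0)^y],\\ M^2&=\lim_L\tfrac12\operatorname{tr}(\Pi\Pi_Z)=\lim_LG_L .\end{aligned} \tag{9}$$

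For either sign of $\tau$ and even $m\le n$, it follows that

$$G_\tau(n)-M^2\le e^{-\delta(n-m)/\xi}\,[G_\tau(m)-M^2], \tag{10}$$

with $M=0$ for $\tau<0$.

**Lemma 3.** (a) If $A$ is an insertion in a bounded region and commutes with $X^{\otimes L}$, then $\Pi A\Pi$ is $\simeq$ a multiple of $\Pi$.

(b) For small $|v|$, the operators $[\mathcal L_{\alpha\beta}(v)-\mathcal L_{\alpha\beta}(0)]\Pi_g$ and $\Pi_g[\mathcal L_{\alpha\beta}(v)-\mathcal L_{\alpha\beta}(0)]$ have norm at most $C|v|$, uniformly in $L$.

*Proof.* (a) $\Pi A\Pi$ is diagonal, and its entries differ by $\simeq\operatorname{tr}(X^{\otimes L}AT^L)$. Read by columns, this torus has transfer matrix $T_X$, which has no vacuum. So the difference is $\simeq0$.

(b) Near $v=0$, $W(v)$ is block triangular with diagonal blocks $1$ and $\bar W(v)$, and $\|\bar W(v)\|\le1/2$. Hence $W_1\cdots W_L$ is bounded uniformly in $L$. So is $\mathcal L_{\alpha\beta}(v)T_g(v+\lambda)$, and by Lemma 2(a) so is $\mathcal L_{\alpha\beta}(v)\Pi_g$. Cauchy's estimate gives the first bound. For the second, take the adjoint and reverse the order of the sites. ∎

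## IV. Spontaneous magnetization

**Proposition 4.** Define $k_*$ by $I'(k_*)/I(k_*)=2\lambda/I$. Then

$$M=\Big(\frac{1-k_*}{1+k_*}\Big)^{1/4},\qquad\text{so that}\quad M\asymp\xi^{-1/8}. \tag{11}$$

This is the Barber-Baxter formula [7]. The proof is an infinitesimal version of Baxter's corner transfer matrix argument, and uses Z-invariance [22].

*Proof.* The curve $\lambda/I=\text{const}$ starts at the Ising point $k=k_*$, $\lambda=I'/2$. There $\sinh^42J=(1+k_*)^2/4k_*$, and (11) is Yang's formula $M^8=1-\sinh^{-4}2J$ [1]. The asymptotics follow from $1-k_*\asymp e^{-\pi I/2\lambda}$ and (4).

It remains to show that $M$ is constant on the curve. A dot denotes $d/dk$ at fixed $\lambda/I$ and $u/I$.

*Step 1: reduction to a quadrant.* The derivative $\dot G_L$ is the sum, over cells, of the covariance of $\sigma_0\sigma_z$ with the logarithmic derivative of the cell weight.

Consider a cell at distance $\rho$ from $\{0,z\}$. It lies in a horizontal or vertical band, of width proportional to $\rho$, that avoids the string. (The string can be drawn either way around the torus.) By Lemmas 2(b) and 3(a), the covariance is $O(e^{-\delta\rho})$. So $\dot G_L$ is bounded, and by symmetry it is eight times the sum over one quadrant at one spin.

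Define $\mathcal A=\check R^{-1}\dot{\check R}$ and

$$\begin{aligned}\mathcal D(u,v)&=\operatorname{tr}_{00'}[\mathcal A(u-v)\mathcal L_0(u)\mathcal L_{0'}(v)],\\ Q_{mn}(u,v)&=\tfrac12\operatorname{tr}[\Pi\Pi_Z\,T(u)^mT(v)^n(1-\Pi)\mathcal D(u,v)].\end{aligned}$$

Since $R(0)=\mathcal P$, the operator $\mathcal D(u,0)S^{-1}$ is $T(u)$ with the vertex next to the seam differentiated. Hence $Q_{mn}(\lambda/2,0)$ is, up to $\simeq$, the covariance for the cell $m$ rows and $n$ columns from the end of the string.

In the strip, the $Q_{mn}$ are analytic and locally bounded uniformly in $L$, except at the poles of $\mathcal A(u-v)$. The only such pole with $0\le u-v\le\lambda/2$ is at $u-v=\lambda'$. We exclude the single point of the curve where $\lambda'=\lambda/2$. Pass to a subsequence of $L$ along which all $Q_{mn}$ converge, and use the same letters for the limits.

*Step 2: the limits depend only on $u-v$.* Take $u,v\in\lambda/2+i\mathbb R$. In $Q_{mn}$, replace $\Pi$ by $T^L$ and $\Pi_Z$ by $T_Z^L$. This expresses $Q_{mn}$ as a difference of two torus partition functions.

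Read each torus by columns. It has a bounded operator, built from $\mathcal A$ and $Z$'s, inserted in one column. Its transfer matrix is of the form $T_1(\lambda/2)$ with imaginary inhomogeneities. By Lemma 2(b), the $L$-th power of that matrix may be replaced by its vacuum projector.

Now shift all row parameters by $i\theta$. In the column picture this only changes the spectral parameter, so the projector is unchanged. In the row picture, $\Pi$ and $\Pi_Z$ are unchanged. Hence $Q_{mn}(u+i\theta,v+i\theta)=Q_{mn}(u,v)$.

By analyticity, $Q_{mn}$ depends only on $u-v$ in the open strip. Lemma 3(b) gives continuity at the edge point $v=0$, uniformly in $L$. Therefore

$$Q_{mn}(\lambda/2,0)=Q_{mn}(3\lambda/4,\lambda/4).$$

*Step 3: the quadrant sum vanishes.* Differentiate the Yang-Baxter equation for three rows $u_1,u_2,u_3$. Multiply by the inverse of the undifferentiated product and trace against the three monodromy matrices. With $\mathcal D_{ij}=\mathcal D(u_i,u_j)$ and $T_{(i)}=T(u_i)$, the result is

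$$\mathcal D_{12}T_{(3)}+T_{(2)}\mathcal D_{13}+\mathcal D_{23}T_{(1)}=T_{(1)}\mathcal D_{23}+\mathcal D_{13}T_{(2)}+T_{(3)}\mathcal D_{12}.$$

Multiplying on the right by $\Pi$ gives

$$(1-T_{(3)})\mathcal D_{12}\Pi+(1-T_{(1)})\mathcal D_{23}\Pi\simeq(1-T_{(2)})\mathcal D_{13}\Pi .$$

By Lemma 2(b), the sum $Q=\sum_{m,n\ge0}Q_{mn}$ converges geometrically in the open strip. Apply $(1-\Pi)\prod_i(1-T_{(i)})^{-1}$ to the last identity. This yields

$$Q(u_1,u_2)+Q(u_2,u_3)=Q(u_1,u_3).$$

On the imaginary axis, $Q$ is thus a continuous additive function of $u-v$. It also has period $4iI$, because the derivative is taken at fixed $u/I$. So $Q\equiv0$.

Steps 1 and 2 now give $\dot G_L\to0$ at all but one point of the curve. By dominated convergence, $M^2=\lim G_L$ is constant. ∎

## V. Upper bound on the correlation function

Fix $w$ and a large constant $A$. For $n$ a large power of two, choose $\tau_n>0$ with $\xi(\tau_n)=n/A$, and put $h(n)=G_{\tau_n}(n)$. By (10), (11) and (G),

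$$h(2n)\le C(n/A)^{-1/4}+e^{-\delta A/2}G_{\tau_{2n}}(n)\le C(n/A)^{-1/4}+\tfrac12h(n).$$

Since $2^{1/4}<2$, the sequence $n^{1/4}h(n)$ is bounded. Monotonicity in $\tau$ and $n$ then gives, for either sign of $\tau$ and even $n>0$,

$$G_\tau(n)\le C\min(n,\xi)^{-1/4}. \tag{12}$$

Together with (10) and (R), this proves part 2 of the Theorem and the upper bounds in parts 1 and 3.

## VI. Lower bound on the correlation function

The main step is the following estimate in the disordered phase.

**Proposition 5.** For small $\tau>0$ and even $x$ with $|x|\le\xi$, we have $G_{-\tau}(x)\ge\delta\,\xi^{-1/4}$.

At $\tau=0$, the matrix (3) is invariant under rotations about the $Y$ axis, and a quarter turn changes a $Z$ string into an $X$ string. In the ordered phase we perform this rotation near one end of the string only, which leaves phase factors around that end. We then move these factors away by analytic continuation. The two devices come from Lieb, Schultz and Mattis [23] and from Reeh and Schlieder [24]. Analyticity from reflection positivity is also used in [11].

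Suppose the proposition fails. Then $\xi^{1/4}\min_xG_{-\tau}(x)\to0$ along a sequence with $\tau\to0$, where $w$ may also vary. We derive a contradiction along a subsequence. For each $\tau$, we take $L$ so large that finite-size errors are negligible at distances up to $\xi^2$.

### A. A positive representation

In the eigenbasis of $Y$, the matrix (3) has the nonnegative eight-vertex weights $(1,1,2w,2\tau)$. We call the eigenvalues of $Y$ *fluxes*. The net flux out of a cell is $4q$. Here $q=\pm1$ for a vertex of weight $2\tau$, which we call a *charge*, and $q=0$ otherwise.

Let $\mathbb E$ be the expectation in this measure. Since $f$ is convex in $\log\tau$, (8) gives

$$\mathbb E\,q^2\to\tau f'(\tau)\le C\xi^{-2}. \tag{13}$$

The operator $Z$ reverses a flux. So the string running down from $0$ to $z$ defines a second positive measure, with expectation $\mathbb E^{\rm tw}$. The ratio of the two partition functions is $G_L$.

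Let $\ell\asymp\varepsilon\xi$ be an even integer, and let $N$ count the charges in $[-2\ell,2\ell]^2$. Differentiating with respect to $\tau$ cell by cell and using (G),

$$\mathbb E^{\rm tw}N\le\mathbb EN+\tau\partial_\tau\log G_L+o(1)\le C\varepsilon^2+\tau\partial_\tau\log G_L+o(1).$$

By (11), $\log[M^2(A\tau)/M^2(\tau)]\le\frac{\pi}{8\mu}\log A+C$, and $\pi/8\mu<1/4$. Fix $A$ large. By Fatou's lemma, some point of $[\tau,A\tau]$ satisfies $\liminf_L\tau\partial_\tau\log G_L\le1/4$.

We replace $\tau$ by this point and choose $L$ accordingly. The replacement can only lower $G_{-\tau}$, and it changes $\xi$ by a bounded factor. For a small fixed $\varepsilon$, we then have

$$\mathbb P^{\rm tw}(N\ge1)\le1/3. \tag{14}$$

Let $\phi$ be smooth, equal to $\pi/2$ on $[-1,1]$ and zero outside $(-2,2)$. Define

$$\Theta=\tfrac12\sum\phi(y/\ell)\,(\text{net flux out of the cell}),$$

summed over the cells with centers $(x,y)$, $|x|<\ell$. Since $\Theta=0$ when $N=0$, (14) gives

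$$|\mathbb E^{\rm tw}e^{i\Theta}|\ge1/3. \tag{15}$$

Now regroup $\Theta$ by bonds. An ordinary bond carries the difference of the coefficients of its two cells. A string bond carries their sum, because the flux is reversed there. This splits $\Theta$ into five pieces:

- a *left* and a *right* piece, $\pm\frac12\sum_y\phi(y/\ell)Y_y$, on the lines $x=\mp\ell$;
- a *top* piece, in $|x|\le\ell$, $\ell\le y\le2\ell$;
- a *bottom* piece, in $|x|\le\ell$, $-2\ell\le y\le-\ell$;
- a term $\pm\frac\pi2Y$ on each of the $\ell$ string bonds just below the origin.

Since $Ze^{\pm i\pi Y/2}$ is a phase times $X$, the last piece turns those $\ell$ bonds into an $X$ string.

### B. Two lemmas

**Lemma 6.** For $U=\exp[\pm\frac i2\sum_j\phi(j/\ell)Y_j]$, we have $\operatorname{tr}[\Pi U^*(1-T)U]\le C/\ell$.

*Proof.* Let $Y_j$ and $Y_j'$ be the fluxes entering and leaving a row, and $V_j$ the fluxes along it. Then

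$$Y_j'-Y_j=V_{j-1}-V_j+4q_j. \tag{16}$$

Put $\phi_j=\phi(j/\ell)$ and $\alpha_j=\phi_{j+1}-\phi_j$. Sum by parts when no charge is present, and use (13) otherwise. This gives

$$\tfrac12\operatorname{tr}[\Pi U^*(1-T)U]\simeq\mathbb E\Big[1-\cos\tfrac12\sum_j\phi_j(Y_j'-Y_j)\Big]\le\tfrac18\mathbb E\Big(\sum_j\alpha_jV_j\Big)^2+C\ell\xi^{-2}.$$

Rotating the lattice gives $\mathbb EV_iV_j\simeq\int t^{|i-j|}d\omega(t)$. Here $\omega$ is the spectral measure of $T$ for $Y_1\Pi/\sqrt2$. It has no vacuum part, because $Y_1$ anticommutes with $Z^{\otimes L}$.

Decompose $\omega=L^{-1}\sum_p\omega_p$ by momentum $p\in(-\pi,\pi]$. With hats denoting unitary Fourier transforms, (16) gives

$$\int(1-t)\,d\omega_p\simeq\tfrac12\mathbb E|\hat Y'(p)-\hat Y(p)|^2\le p^2\,\mathbb E|\hat V(p)|^2+16\,\mathbb E|\hat q(p)|^2 .$$

On the support of $\omega_p$, Lemma 2 gives $(1-t)^2\ge\delta(p^2+\xi^{-2})$. Divide by this bound and sum over $p$:

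$$\int\frac{d\omega}{1-t}\le C\,(\mathbb EV^2+\xi^2\,\mathbb Eq^2)\le C .$$

Finally, $\sum_{i,j}\alpha_i\alpha_jt^{|i-j|}\le C/[\ell(1-t)]$. For $t\ge0$ this follows from $\sum\alpha_j^2\le C/\ell$. For $t<0$ it follows by Abel summation, from $\sum|\alpha_{j+1}-\alpha_j|\le C/\ell$ and $\sum|\alpha_j|\le C$. ∎

**Lemma 7.** Along a sequence $\ell\to\infty$, let $\nu_\ell$ be complex measures on the cone $|p|\le CE$, with bounded total variation. Assume they are *tight*: $|\nu_\ell|\{E>A/\ell\}\to0$ as $A\to\infty$, uniformly in $\ell$. Put

$$\psi_\ell(s,y)=\int e^{-sE+iyp}\,d\nu_\ell ,$$

and suppose $|\psi_\ell(0,0)|\ge\delta$. Then every nonempty open subset of $\{s>0\}$ contains a point $(s,y)$ such that $|\psi_\ell(\ell s,\ell y)|$ stays bounded away from zero along a subsequence. The arguments may be rounded to even integers.

*Proof.* After rescaling $E$ and $p$ by $\ell$, a subsequence of the measures converges weakly. The limiting function $\psi$ is continuous for $s\ge0$ and nonzero at the origin. By the cone condition it is real analytic for $s>0$. So it cannot vanish on an open set. ∎

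### C. Moving the phase factors

Let $\Psi$ be the expectation in (15), with the left, right and top pieces possibly translated.

Suppose a horizontal or vertical line, at distance $h\ge\ell/2$ from the origin, separates one piece from the other pieces and from the string. Cut the torus along this line, and insert $\Pi$ on a distant parallel line. Translating the piece by even distances, $s$ away from the line and $y$ along it, gives

$$\Psi\simeq\frac{\operatorname{tr}(B_1^*T^sS^yB_2)}{2G_L}=\int e^{-sE+iyp}\,d\nu. \tag{17}$$

Here $B_1$ is the band containing the piece, and $B_2$ is the band containing everything else. The total variation of $\nu$ is at most $\|B_1\|\|B_2\|/2G_L$, in Hilbert-Schmidt norm.

All weights are nonnegative in the $Y$ basis, so deleting the phase factors can only increase these norms. Hence $\|B_1\|^2\le2+o(1)$. For $B_2$ there are two cases.

- *Vertical line.* The doubled band contains two parallel strings. They can be redrawn as two distant strings of length $2h$. By Lemma 3(a), $\|B_2\|^2\le2G_\tau(2h)^2+o(1)$.
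- *Horizontal line above the origin.* Then
$$\|B_2\|^2\le\operatorname{tr}(\Pi\Pi_Z)\operatorname{tr}(\Pi_ZT^{2h})+o(1)=4M^2G_\tau(2h)+o(1).$$

By (11) and (12), both bounds are at most $CM^4$. So $\nu$ has bounded total variation. By Lemma 2(c) it is supported in the cone.

The measure $\nu$ is also tight. For a side piece, $B_1=U\Pi$, and Lemma 6 with the Cauchy-Schwarz inequality gives $|\nu|\{E>A/\ell\}\le CA^{-1/2}$. If instead the piece is at least $\ell/2$ from the line, then $B_1$ contains the factor $T^{\ell/2}$.

Starting from (15), we apply Lemma 7 four times.

1. Cut at $x=-\ell$. Move the left piece outward and down, below $y=-\ell$.
2. Cut at $x=\ell$. Do the same with the right piece.
3. Cut at $y=\ell/2$. Move the top piece up and to the left, at least $2\ell$ beyond all the others.
4. Cut vertically midway between it and the others. Move it further left and down, below $y=-\ell$.

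Along a subsequence, $|\Psi|$ is still bounded away from zero. Above the line $y=-\ell$ there is now only the $X$ string of length $\ell$.

Cut along this line. The upper band is $T_X^\ell\Pi$ up to a phase, and by (9) its squared norm is $2G_{-\tau}(2\ell)+o(1)$. The squared norm of the lower band is at most $\operatorname{tr}(\Pi\Pi_Z)+o(1)=2M^2+o(1)$. Hence $|\Psi|\le G_{-\tau}(2\ell)^{1/2}/M+o(1)$, which gives

$$G_{-\tau}(2\ell)\ge\delta M^2. \tag{18}$$

Apply Lemma 7 once more, to $M^{-2}G_{-\tau}(2\ell+s,y)$. By (9) this is the transform of a positive measure on the cone. By (12) that measure satisfies $\int e^{E\ell}d\nu\le C$, so it is bounded and tight.

We obtain $G_{-\tau}\ge\delta M^2$ at a point whose coordinates are even and exceed any prescribed multiple of $\xi$. By (R), the bound extends to all points with smaller even coordinates. It extends to points with two odd coordinates by (G), since $G_{-\tau}(1,1)\ge\tanh J$. As $M^2\asymp\xi^{-1/4}$, this contradicts the choice of the sequence and proves Proposition 5. ∎

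### D. Proof of the Theorem

Let $x$ be even and large, with $|x|\le\xi(\tau)$. Choose $\tau'\ge|\tau|$ with $\xi(\tau')=|x|$. By (G) and Proposition 5,

$$G_\tau(x)\ge G_{-\tau'}(x)\ge\delta|x|^{-1/4}.$$

Bounded $x$ are covered by (G) alone. This completes part 1.

It follows that $G_\tau(x)-M^2\ge\delta|x|^{-1/4}-C\xi^{-1/4}$ for even $x$ with $0<|x|\le\xi$. Summing over $|x|$ up to a small multiple of $\xi$ gives $\chi\ge\delta\xi^{7/4}$. This completes part 3. ∎

## VII. Conclusion and discussions

We have proved $\eta=1/4$, equivalently $y_{h1}=15/8$, on the whole critical line of the model (1). The same holds for the isotropic eight-vertex model with any positive four-spin coupling. By (L), part 1 of the Theorem holds in every translation-invariant Gibbs state.

The bounds are sharp up to constants. So the critical correlation on sublattice A has no logarithmic factor at any ratio $r$. This includes the four-state Potts point, where Ref. [9] observed the absence of such factors numerically.

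At fixed $r$, we have $|\tau|\asymp|K-K_c|$ and $\mu=\mu_c+O(\tau)$. With $y_t=2\mu_c/\pi$, the susceptibility of sublattice A therefore obeys

$$\chi\asymp|K-K_c|^{-7/(4y_t)}$$

on both sides of the transition. The exponent is $21/16$ for uniform couplings and $7/6$ at $r^*$.

These results concern the infinite lattice and do not determine amplitudes. We have not treated the exponent $y_{h2}$ of sublattice B or the cluster dimensions measured in Ref. [9].
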